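\documentclass[11pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{examples}[theo]{Examples}
\newtheorem{question}[theo]{Question}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\rk}{rk}

\begin{document}
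\title{Anticanonical divisors of Fano manifolds and their components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a log canonical anticanonical divisor on a Fano manifold of dimension $n$ has at most $3n$ irreducible components. Equality holds only for the toric boundary of a product of sextic del Pezzo surfaces. For toric manifolds this is Batyrev's conjecture, proved by Casagrande; here no group action is assumed. As a consequence, the Picard number is less than $3n$ whenever the components of such a divisor span the N\'eron--Severi space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex Fano manifold of dimension $n$. A \emph{Calabi--Yau boundary} on $X$ is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\Q 0$. The basic case is a normal crossing member of $|-K_X|$. We write $N(\Delta)$ for the number of components of $\Delta$ with coefficient one.

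\begin{examples}\label{ex}
\ 
\begin{enumerate}
\item If $X$ is toric and $\Delta$ is the toric boundary, then $N(\Delta)=n+\rho(X)$.
\item A del Pezzo surface of degree $d\in\{3,4,5,6\}$ contains an anticanonical cycle of $d$ lines. For $d=5$ these lines form a basis of the Picard group. A product of quintic del Pezzo surfaces thus has a boundary with $N(\Delta)=\rho(X)=5n/2$.
\item An anticanonical divisor that is not log canonical can have about $n^2/4$ components. The $\PP^a$-bundle $\PP(\sO^{\oplus a}\oplus\sO(b))$ over $\PP^b$ is Fano, with anticanonical class $(a+1)E+(ab+b+1)h$. Here $E=\PP(\sO^{\oplus a})$ and $h$ is the pull-back of a hyperplane.
\item If $-K_X$ is only nef and big, $N(\Delta)$ can be exponential in $n$. The toric boundary of the permutohedral variety has $2^{n+1}-2$ components.
\end{enumerate}
\end{examples}

Our interest in $N(\Delta)$ comes from the problem of controlling the Mori cone of $X$ by a small amount of geometry. Bonavero and H\"oring \cite[Question 1.2]{BH07} asked whether this cone is generated by the components of the degenerations of a quasi-line $l\subset X$, when there is one. In this generality the answer is no. Let $X$ be the blow-up of $\PP^2$ in five general points and $l$ the pull-back of a line. Every component $C$ of a degeneration satisfies $l\cdot C\le l^2=1$, so none lies in the extremal ray of the conic through the five points. In fact even the dimension of the Mori cone is poorly understood. Products of del Pezzo surfaces of degree one suggest the following question (see \cite{Deb03}).

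\begin{question}\label{q}
Does every Fano manifold of dimension $n$ satisfy $\rho(X)\le 9n/2$?
\end{question}

This is known for $n\le4$, the last case being due to Casagrande \cite{Cas24}. The generalised Mukai inequality $\rho(X)(i_X-1)\le n$ was conjectured in \cite{BCDD03} and has recently been proved in \cite{OAI26}. It says nothing when the pseudo-index $i_X$ equals one. In that case the model result is the solution of Batyrev's conjecture.

\begin{theo}[\cite{Cas06}]\label{cas}
The toric boundary of a toric Fano manifold of dimension $n$ has at most $3n$ components. Equality holds if and only if the manifold is a product of del Pezzo surfaces of degree six.
\end{theo}

Casagrande's proof covers $\Q$-factorial Gorenstein toric Fano varieties. The equivalent bound $\rho\le 2n$ was extended to $\Q$-factorial Gorenstein spherical Fano varieties by Gagliardi and Hofscheier \cite{GH15}, and to all Gorenstein toric Fano varieties by He and Nill \cite{HN26}. These proofs all take place in a polytope supplied by a group action. Our main result is that, for manifolds, theorem \ref{cas} holds without one.

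\begin{thmA}
Let $X$ be a Fano manifold of dimension $n$, and let $D\in|-K_X|$ be such that $(X,D)$ is log canonical. Then $D$ has at most $3n$ irreducible components. Equality holds if and only if $X$ is a product of del Pezzo surfaces of degree six and $D$ is its toric boundary.
\end{thmA}

The inequality is a case of a bound in which the dimension of $X$ does not appear.

\begin{thmB}
Let $\Delta$ be a Calabi--Yau boundary on a Fano manifold $X$. If every log canonical centre of $(X,\Delta)$ has codimension at most $k$, then $N(\Delta)\le 3k$.
\end{thmB}

For instance, a simple normal crossing anticanonical divisor whose dual complex has dimension $k-1$ has at most $3k$ components. For question \ref{q} we obtain the following.

\begin{corC}
Let $\Delta$ be a Calabi--Yau boundary on a Fano manifold $X$ of dimension $n$. Then
\[
\rho(X)\le 3n+\rk\Pic(X\setminus\lfloor\Delta\rfloor).
\]
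If $\Delta$ is reduced and its components span $N^1(X)$, then $\rho(X)\le 3n-1$.
\end{corC}

By example \ref{ex}(2), the toric and spherical bound $2n$ fails in this class. We do not bound $\rk\Pic(X\setminus\lfloor\Delta\rfloor)$, so question \ref{q} is not settled in general.

The final count is that of Casagrande, as simplified by \O bro \cite{Obr08}. In the toric case one sorts the vertices of the Fano polytope by their lattice distance from a facet. The vertices at distance one lie on adjacent facets, by a lemma of Nill \cite[Lemma 5.5]{Nil05}. For a well chosen facet, the average distance is at most one.

Our work consists in giving these statements a meaning, and a proof, when there is no polytope. Facets are replaced by minimal log canonical centres. The distance is replaced by a base locus threshold, which we show to be an integer in section \ref{slevels}. Section \ref{sone} proves the analogue of Nill's lemma, and section \ref{sspecial} finds the well chosen centre. All three steps use the spectrum of the Cox ring. The idea of counting boundary components there is taken from the characterisation of toric varieties by Brown, McKernan, Svaldi and Zong \cite{BMSZ18}. Their theorem was applied to the Mukai conjecture for spherical varieties in \cite{GHP25}.

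\section{Notation and basic results}

We work over $\C$ and use the terminology of \cite{Kol13} for pairs. Throughout, $X$ is a Fano manifold of dimension $n$ and $H=-K_X$. We fix a Calabi--Yau boundary $\Delta$ with $\lfloor\Delta\rfloor=D_1+\dots+D_N$. The theorems are trivial for $N=0$, so we assume $N\ge1$.

\subsection{Places and centres}

Let $(V,B)$ be a quasi-projective log canonical pair. A \emph{place} is a quasi-monomial valuation of $\C(V)$ that has a centre on $V$ and log discrepancy zero. On any log resolution, the places are the monomial valuations along the strata of the coefficient one part of the crepant boundary. We allow the trivial valuation.

A \emph{centre} is the centre of a place, that is, a log canonical centre or $V$ itself. The centres of a dlt pair are called \emph{strata}. We need two known results.

\begin{theo}[\cite{Amb06}, {\cite[Thm.~7.8]{Kol13}}]\label{amb}
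There are finitely many centres, and every union of centres is seminormal. If $W_1$ and $W_2$ are unions of centres, then the scheme $W_1\cap W_2$ is reduced and is a union of centres.
\end{theo}

\begin{theo}[{\cite[Thm.~10 and its proof]{Kol11}}]\label{link}
Let $(V',B')$ be dlt, and let $h:V'\to S$ be a proper morphism with connected fibres such that $K_{V'}+B'\sim_{\Q,h}0$.
\begin{enumerate}
\item Let $s\in S$. Let $Z_0$ be minimal among the strata whose image contains $s$, and let $E$ be any stratum whose image contains $s$. Then there are $m\ge 0$ and strata $Z_j,W_j$ for $1\le j\le m$ such that
\[
Z_{j-1}\cup Z_j\subset W_j,\qquad h(W_j)=h(Z_j)=h(Z_0),\qquad Z_m\subset E.
\]
\item If $S$ is a point and $\lfloor B'\rfloor$ is disconnected, then there are exactly two strata other than $V'$.
\end{enumerate}
\end{theo}

By theorem \ref{amb}, a centre that meets a minimal centre $Z$ contains it. We say that a centre is \emph{adjacent} to $Z$ if it is minimal among the centres strictly containing $Z$.

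\subsection{Three lemmas}

\begin{lemm}\label{snc}
Let $E_1,\dots,E_m$ be distinct components of $\lfloor B\rfloor$ that are Cartier. Let $S$ be an irreducible component of $E_1\cap\dots\cap E_m$. Then $\codim S=m$. Near the generic point of $S$, the variety $V$ is smooth and $B=E_1+\dots+E_m$ has simple normal crossings.
\end{lemm}

\begin{proof}
By induction on $m$, no component of $E_1\cap\dots\cap E_{m-1}$ lies in $E_m$. Hence $\codim S=m$. Repeated use of theorem \ref{amb} shows that $E_1\cap\dots\cap E_m$ is reduced. So the equations of the $E_j$ form a regular system of parameters at the generic point of $S$. The order of vanishing along $S$ already has log discrepancy zero for $\sum E_j$, so no other component of $B$ contains $S$.
\end{proof}

A family of valuations $(w_\varepsilon)_{\varepsilon\ge0}$ is \emph{continuous} if $w_\varepsilon(f)$ is continuous in $\varepsilon$ for every $f\neq0$.

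\begin{lemm}\label{cons}
Let $(V,B)$ be log canonical.
\begin{enumerate}
\item Let $P\subset O$ be centres. There is a continuous family of places $w_\varepsilon$ with centre $O$ for $\varepsilon=0$ and centre $P$ for $\varepsilon>0$.
\end{enumerate}
Suppose moreover that $V$ is projective and $K_V+B\sim_\Q0$, and let $Z$ be a minimal centre.
\begin{enumerate}
\setcounter{enumi}{1}
\item Let $f:V\to S$ be a proper morphism with connected fibres. Suppose that a centre $D$ satisfies $Z\not\subset D$ and $f(Z)\subset f(D)$. Then there is a centre $W\supsetneq Z$ with $f(W)=f(Z)$.
\item A centre $W$ adjacent to $Z$ contains at most one centre other than $Z$ and $W$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $g:(V',B')\to(V,B)$ be a dlt modification. The centres are the images of the strata.

(1) Let $E$ be any stratum with $g(E)=O$, and let $Z_0$ be minimal among the strata with image $P$. Theorem \ref{link}(1), at the generic point of $P$, gives a stratum $E'\subset E$ with $g(E')=P$. Let $w_\varepsilon$ be the monomial valuation at the generic point of $E'$ with weight $1$ on the components of $\lfloor B'\rfloor$ containing $E$, and weight $\varepsilon$ on the other components containing $E'$. This family has the required centres.

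(2) Let $s$ be the generic point of $f(Z)$ and put $h=f\circ g$. Inside a stratum with image $Z$, choose $Z_0$ minimal with $s\in h(Z_0)$. As $Z$ is minimal, $g(Z_0)=Z$. Apply theorem \ref{link}(1) to a stratum $E$ with $g(E)=D$. Then $g(Z_m)\neq Z$. Let $j$ be the first index with $g(Z_j)\ne Z$. The centre $W=g(W_j)$ contains both $Z$ and $g(Z_j)$, and $g(Z_j)\not\subset Z$ by minimality. Moreover $f(W)=f(Z)$.

(3) Let $E$ be minimal among the strata with image $W$. Adjunction gives a dlt pair $(E,B_E)$ with $K_E+B_E\sim_\Q0$, whose strata are the strata of $V'$ contained in $E$. By the proof of (1), every centre contained in $W$ is the image of one of them.

Each component of $\lfloor B_E\rfloor$ maps onto a centre strictly contained in $W$. Such a centre equals $Z$ or is disjoint from $Z$. So if $W$ contains a centre other than $Z$ and $W$, then $\lfloor B_E\rfloor$ is disconnected. We conclude by theorem \ref{link}(2).
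\end{proof}

\begin{lemm}\label{stable}
Let $v_\varepsilon$ be a continuous family of places of $(X,\Delta)$. If the centre of $v_0$ is a minimal centre $Z$, then $v_\varepsilon$ has centre $Z$ for all small $\varepsilon$.
\end{lemm}

\begin{proof}
Choose nonzero sections $s_0,\dots,s_m$ of a line bundle such that $s_1,\dots,s_m$ cut out $Z$ and $s_0|_Z\neq0$. For $j\ge1$ we have $v_0(s_j/s_0)>0$, hence $v_\varepsilon(s_j/s_0)>0$ for small $\varepsilon$. So the centre of $v_\varepsilon$ lies in $Z$, and equals $Z$ by minimality.
\end{proof}

\subsection{The Cox ring}

The group $\Pic X$ is free, and we view it as a lattice in $N^1(X)$. The Cox ring
\[
R=\bigoplus_{L\in\Pic X}H^0(X,L)
\]
is a finitely generated normal domain \cite{BCHM10,ADHL15}. The torus $T=\Hom(\Pic X,\C^*)$ acts on $Y=\Spec R$.

Let $Y^\circ\subset Y$ be the open set where some section of an ample line bundle is nonzero. Its complement has codimension at least two, and there is a Zariski locally trivial $T$-torsor $\pi:Y^\circ\to X$. The homogeneous elements of nonzero degree all vanish at one point, the \emph{vertex} of $Y$.

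For a subvariety $W\subset X$, let $O(W)$ be the closure of $\pi^{-1}(W)$. Its ideal is spanned by the sections that vanish identically on $W$. Let $\Gamma$ be the closure of $\pi^*\Delta$, and let $x_i\in R$ be the section defining $D_i$. Thus $O(D_i)$ is the Cartier divisor $\{x_i=0\}$.

The first assertion of the next lemma is known \cite{GOST15,KO15}. We recall the argument, because we also need the description of the places.

\begin{lemm}\label{cox}
The pair $(Y,\Gamma)$ is log canonical, and $O(W)$ is a centre for every centre $W$ of $(X,\Delta)$. Every place $w$ of $(Y,\Gamma)$ is $T$-invariant and restricts to a place $v$ of $(X,\Delta)$. Moreover there is a class $\beta\in N_1(X)$ such that
\begin{equation}\label{val}
w(f)=v(\divi f)+L\cdot\beta\qquad\text{for all }0\neq f\in H^0(X,L).
\end{equation}
\end{lemm}

\begin{proof}
Let $\eta$ be a rational $m$-canonical form on $X$ with divisor $-m\Delta$. Its product with the $m$-th power of the invariant volume form of $T$ is a rational $m$-canonical form on $Y$, with divisor $-m\Gamma$. So $(Y,\Gamma)$ is crepant birational to $(X,\Delta)\times(\overline T,\partial T)$, where $\overline T$ is a smooth toric compactification of $T$.

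This product is proper and log canonical. On the product of a log resolution of $X$ with $\overline T$, one sees that its places are $T$-invariant and restrict to places of $X$. The assertion on $O(W)$ holds because $\pi$ is smooth.

Finally, trivialise $\pi$ near the generic point of the centre of $v$. Then $f=\varphi\,t^L$, where $\varphi$ is a local equation of $\divi f$ and $t^L$ is a character of $T$. Define $\beta$ by $L\cdot\beta=w(t^L)$.
\end{proof}

\section{Minimal centres and levels}\label{slevels}

In this section and the next, $Z$ is a minimal centre of $(X,\Delta)$ and $O=O(Z)$. Put
\[
F(Z)=\{i\mid Z\subset D_i\}.
\]
By lemma \ref{snc} we have $|F(Z)|\le\codim Z$. For $i\notin F(Z)$, the divisor $D_i$ is disjoint from $Z$.

Let $\sigma_Z\subset N^1(X)$ be the cone generated by the degrees of the sections that do not vanish identically on $Z$. It is the weight cone of the finitely generated domain $\C[O]$, so it is rational polyhedral. A rational class lies in $\sigma_Z$ if and only if its stable base locus does not contain $Z$.

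The cone $\sigma_Z$ is strictly convex, since it lies in the effective cone. It contains the ample class $H$ in its interior, and it contains $D_i$ for every $i\notin F(Z)$.

Let $\beta\in\sigma_Z^\vee$. The homogeneous elements of $\C[O]$ whose degree is positive on $\beta$ span a prime ideal. We denote by $O^\beta\subset O$ the subvariety it defines.

\begin{lemm}\label{faces}
Every centre $P$ of $(Y,\Gamma)$ contained in $O$ equals $O^\beta$ for some $\beta\in\sigma_Z^\vee$.
\end{lemm}

\begin{proof}
Take the family $w_\varepsilon$ of lemma \ref{cons}(1), and let $v_\varepsilon$ be its restriction to $\C(X)$. The centre of $v_0$ is $Z$. By lemma \ref{stable} we can fix $\varepsilon>0$ such that $v_\varepsilon$ has centre $Z$.

Let $\beta$ be the class attached to $w_\varepsilon$ by \eqref{val}. If $f\in H^0(X,L)$ and $f|_Z\neq0$, then $L\cdot\beta=w_\varepsilon(f)\ge0$. Thus $\beta\in\sigma_Z^\vee$, and such an $f$ vanishes on $P$ if and only if $L\cdot\beta>0$. The ideal of $P$ is homogeneous, so $P=O^\beta$.
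\end{proof}

A \emph{wall} of $Z$ is the primitive generator $\beta\in\Hom(\Pic X,\Z)$ of an extremal ray of $\sigma_Z^\vee$. The next proposition replaces the lattice structure of the toric case.

\begin{prop}\label{walls}
Every wall $\beta$ of $Z$ satisfies $\sum_{i\notin F(Z)}D_i\cdot\beta\le1$.
\end{prop}

\begin{proof}
Put $x=\prod_{i\notin F(Z)}x_i$ and $d=\deg x\cdot\beta$, and suppose $d>0$. Then $O^\beta$ is contained in a component $P$ of $O\cap\{x=0\}$. This component is a divisor in $O$, and it is a centre by theorem \ref{amb}.

By lemma \ref{faces} we have $P=O^{\beta'}$ with $\beta'\neq0$. The inclusion $O^\beta\subset O^{\beta'}$ shows that $\beta'$ vanishes on the facet $\sigma_Z\cap\beta^\perp$. So $\beta'$ is a positive multiple of $\beta$, and $P=O^\beta$.

The scheme $O\cap\{x=0\}$ is reduced by theorem \ref{amb}. Hence $\sO_{O,P}$ is a discrete valuation ring with uniformiser $x$.

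Let $f\in\C[O]$ be homogeneous and nonzero, of order $m$ along $P$. Then $f/x^m$ is a unit of $\sO_{O,P}$. Its ideal of denominators is homogeneous, so it is a quotient of two homogeneous elements that do not vanish on $P$. Their degrees are orthogonal to $\beta$, and therefore $\deg f\cdot\beta=md$.

The degrees of such elements $f$ include all very ample classes, so they generate $\Pic X$. As $\beta$ is primitive, $d=1$.
\end{proof}

Let $i\notin F(Z)$. Since $\sigma_Z$ is strictly convex, some wall is positive on $D_i$. By the proposition, any such wall has degree one on $D_i$, and degree zero on $D_j$ for all other $j\notin F(Z)$.

\begin{defi}
For $i\notin F(Z)$, the \emph{level} of $D_i$ with respect to $Z$ is the positive integer
\[
c_i(Z)=\min\{H\cdot\beta\mid \beta\text{ is a wall of $Z$ with }D_i\cdot\beta=1\}.
\]
For $i\in F(Z)$ we put $c_i(Z)=0$.
\end{defi}

Thus for $i\notin F(Z)$ the level is the largest $t$ such that $H-tD_i\in\sigma_Z$. Each wall is positive on at most one of these divisors, so they can all be subtracted at the same time:
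\begin{equation}\label{GZ}
G_Z:=H-\sum_{i=1}^Nc_i(Z)D_i\ \in\ \sigma_Z.
\end{equation}

\section{Divisors of level one}\label{sone}

We show that at most $\codim Z$ of the divisors $D_i$ have level one. Each of them meets a centre adjacent to $Z$, and there are few such centres.

\subsection{Adjacency}

\begin{prop}\label{adj}
If $c_i(Z)=1$, then $D_i$ meets a centre adjacent to $Z$.
\end{prop}

\begin{proof}
Choose a wall $\beta$ with $H\cdot\beta=D_i\cdot\beta=1$. Let $L\in\Pic X$ lie in the relative interior of the facet $\tau=\sigma_Z\cap\beta^\perp$; if $\rho(X)=1$, this means $L=0$. After replacing $L$ by a multiple, there is a section $g\in H^0(X,L)$ with $g|_Z\ne0$.

\smallskip
\emph{Step 1. There is a centre $W$ adjacent to $Z$ such that}
\[
(*)\qquad\text{\emph{for all $m\ge1$, every section of $mL$ vanishing on $Z$ vanishes on $W$.}}
\]

For an integer $a\gg0$, put
\[
S=\Proj\bigoplus_m H^0(X,mL),\qquad X'=\Proj\bigoplus_m H^0\bigl(X,m(aL+H)\bigr).
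\]
The class $aL+H$ is big, so the natural map $\phi:X\dashrightarrow X'$ is a birational contraction. As $a$ is large, $L$ lies in the closure of the Mori chamber of $aL+H$. Hence the natural map $X\dashrightarrow S$ factors through a morphism $f:X'\to S$ with connected fibres \cite{HK00}.

The sections $g^{am}h$ with $h\in H^0(X,mH)$ show that $\phi$ is an open immersion on $X_g=\{g\neq0\}$. Since $\phi$ is a contraction and $K_X+\Delta\sim_\Q0$, the pair $(X',\phi_*\Delta)$ is crepant birational to $(X,\Delta)$. So it is log canonical and has the same places.

The strict transform $Z'$ of $Z$ is a centre of $X'$. We check that it is minimal. Let $P\subset Z'$ be a centre, and take the family of places given by lemma \ref{cons}(1). By lemma \ref{stable}, for small $\varepsilon>0$ its centre on $X$ is $Z$. Its centre on $X'$ is then $Z'$, so $P=Z'$.

Since $(mL-D_i)\cdot\beta=-1$, the class $mL-D_i$ is not in $\sigma_Z$. So a section of $mL$ vanishing on $D_i$ also vanishes on $Z$. In particular $D_i$ meets $X_g$. Its strict transform $D_i'$ is a centre with $Z'\not\subset D_i'$ and $f(Z')\subset f(D_i')$.

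Lemma \ref{cons}(2) now gives a centre $W'\supsetneq Z'$ with $f(W')=f(Z')$. It meets $\phi(X_g)$, so it is the strict transform of a centre of $X$ that strictly contains $Z$ and satisfies $(*)$. Take for $W$ an adjacent centre contained in this one.

\smallskip
\emph{Step 2. Suppose that $W\cap D_i=\emptyset$, and put $Q=O(W)$. If $mH$ is very ample and $h\in H^0(X,mH)$, then $h/x_i^m$ is integral over $\C[Q]$.}

Let $Q'$ be a component of $Q\cap\{x_i=0\}$. By theorem \ref{amb}, the ring $\sO_{Q,Q'}$ is a discrete valuation ring with uniformiser $x_i$. Let $u$ be its valuation, and let $u_0$ be the restriction of $u$ to $\C(W)$. Trivialise $\pi$ near the generic point of the centre of $u_0$. As in lemma \ref{cox}, we find $\gamma\in\Hom(\Pic X,\Z)$ such that
\[
u(s)=u_0(\divi s|_W)+\deg s\cdot\gamma
\]
for every section $s$ with $s|_W\neq0$.

Since $W\cap D_i=\emptyset$, we have $Q'\subset Y\setminus Y^\circ$. So every section of $mH$ vanishes on $Q'$. Applying the formula to a section that is nonzero at the centre of $u_0$ gives $H\cdot\gamma>0$. As $\gamma$ is integral, $H\cdot\gamma\ge1$.

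It follows that $u(h)\ge m$ for every $h\in H^0(X,mH)$. This holds for each $Q'$, so $h/x_i^m$ has no pole on the normalisation of $Q$.

\smallskip
\emph{Step 3. Conclusion.}

Assume that $W\cap D_i=\emptyset$. Choose $m\gg0$ and $h\in H^0(X,mH)$ vanishing on $Z$ but not on $W$.

The class $H-D_i$ lies in $\beta^\perp$, and $L$ lies in the relative interior of $\tau$. So $bL-m(H-D_i)\in\tau$ for an integer $b\gg0$. Choose $e\ge1$ and a section $g'$ of $e\bigl(bL-m(H-D_i)\bigr)$ with $g'|_Z\neq0$. Consider the rational function
\[
y=g'\,(h/x_i^m)^e
\]
on $Q$. It is nonzero, homogeneous of degree $ebL$, and integral over $\C[Q]$ by step 2. So it satisfies an equation
\[
y^d+a_1y^{d-1}+\dots+a_d=0,\qquad a_j\in H^0(X,jebL).
\]
Taking $d$ minimal, we have $a_d|_W\neq0$.

On the other hand, $y$ is regular at the generic point of $O$ and vanishes there. Hence $a_d|_Z=0$, which contradicts $(*)$.
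\end{proof}

\subsection{Counting adjacent centres}

The first part of the next lemma is close to the bounds of Schwede and Tucker \cite{ST10} on the number of centres through a point.

\begin{lemm}\label{count}
At most $\codim Z$ centres are adjacent to $Z$. Each of them meets at most one divisor $D_i$ with $i\notin F(Z)$.
\end{lemm}

\begin{proof}
Let $W_1,\dots,W_p$ be the adjacent centres, and let $z$ be a smooth point of $Z$. For the first assertion we may assume $p\ge2$.

By theorem \ref{amb}, the scheme $W_a\cap\bigcup_{b\ne a}W_b$ is a reduced union of centres strictly contained in $W_a$. So it coincides with $Z$ near $z$. Taking Zariski tangent spaces, we get
\[
T_zW_a\cap\sum_{b\neq a}T_zW_b=T_zZ.
\]
Thus the nonzero subspaces $T_zW_a/T_zZ$ of $T_zX/T_zZ$ are in direct sum. Since $X$ is smooth, $p\le\codim Z$.

Suppose that an adjacent centre $W$ meets $D_i$ and $D_j$, where $i\ne j$ are not in $F(Z)$. Both intersections are unions of centres disjoint from $Z$. By lemma \ref{cons}(3), they equal one and the same centre $Z^*\subsetneq W$. The product of local equations of $D_i$ and $D_j$ then lies in the square of the maximal ideal of $\sO_{W,Z^*}$. So $W\cap(D_i\cup D_j)$ is not reduced, contrary to theorem \ref{amb}.
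\end{proof}

Let $r(Z)$ be the number of indices $i$ with $c_i(Z)=1$. Proposition \ref{adj} and lemma \ref{count} give $r(Z)\le\codim Z$. All other nonzero levels are at least two, so
\begin{equation}\label{lower}
\sum_{i=1}^Nc_i(Z)\ \ge\ 2N-2|F(Z)|-r(Z)\ \ge\ 2N-3\codim Z.
\end{equation}

\section{Special centres}\label{sspecial}

In the toric case one chooses a facet whose cone contains the sum of all the vertices. So we need a substitute for the sum of the valuations defined by the $D_i$. These divisors need not meet on $X$, but on $Y$ they all pass through the vertex.

\begin{prop}\label{special}
Let $\lambda_1,\dots,\lambda_N$ be positive real numbers. There is a place $v$ of $(X,\Delta)$ such that
\[
\sum_{i=1}^N\lambda_ic_i(Z)+v(\Delta)\ \le\ \sum_{i=1}^N\lambda_i
\]
for every minimal centre $Z$ contained in the centre of $v$.
\end{prop}

\begin{proof}
The set $\{x_1=\dots=x_N=0\}\subset Y$ contains the vertex. Let $S$ be one of its irreducible components. By lemma \ref{snc}, near the generic point of $S$ the variety $Y$ is smooth, the $x_i$ form a regular system of parameters, and $\Gamma=\{x_1\cdots x_N=0\}$.

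Let $w$ be the monomial valuation at this point with $w(x_i)=\lambda_i$. It is a place of $(Y,\Gamma)$. Let $v$ and $\beta$ be given by lemma \ref{cox}. Applying \eqref{val} to a section that defines a multiple of $\Delta$ gives
\[
\sum\lambda_i=w(\Gamma)=v(\Delta)+H\cdot\beta.
\]

Let $Z$ be a minimal centre contained in the centre of $v$. By \eqref{GZ} there are $m\ge1$ and $g\in H^0(X,mG_Z)$ with $g|_Z\neq0$. The section
\[
f=g\prod_i x_i^{mc_i(Z)}\in H^0(X,mH)
\]
does not vanish identically on $Z$, so $v(\divi f)=0$. Since $w(g)\ge0$, we obtain
\[
m\,H\cdot\beta=w(f)\ge m\sum\lambda_ic_i(Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem B]
Take all $\lambda_i=1$ in proposition \ref{special}, and choose a minimal centre $Z$ in the centre of $v$. Together with \eqref{lower} this gives
\begin{equation}\label{final}
N+v(\Delta)\le 2|F(Z)|+r(Z)\le3\codim Z.\qedhere
\end{equation}
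\end{proof}

\begin{proof}[Proof of theorem A]
Take $\Delta=D$. The inequality follows from theorem B, and products of sextic del Pezzo surfaces attain it. Suppose now that $N=3n$.

A nontrivial place $v$ satisfies $v(D)>0$, since $v(D)$ equals its log discrepancy on the smooth variety $X$. So the place in \eqref{final} is trivial. Its centre is $X$, hence $\sum_ic_i(Z)\le N$ for \emph{every} minimal centre $Z$. Comparing with \eqref{lower}, we see that every minimal centre is a point and satisfies
\[
|F(Z)|=r(Z)=n,\qquad \sum_ic_i(Z)=N.
\]
Write $c(Z)=(c_i(Z))_i\in\R^N$ and $\one=(1,\dots,1)$.

\smallskip
\emph{Step 1. The point $\one$ lies in the relative interior of the convex hull of the $c(Z)$.}

Otherwise there is $\lambda\in\R^N$ such that $\langle\lambda,c(Z)-\one\rangle\ge0$ for all $Z$, with strict inequality for some $Z$. Adding a multiple of $\one$ to $\lambda$ does not change these numbers, so we may assume that all $\lambda_i>0$.

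The place given by proposition \ref{special} then satisfies $v(D)=0$, so it is trivial. Hence $\langle\lambda,c(Z)-\one\rangle\le0$ for all $Z$, a contradiction.

\smallskip
\emph{Step 2. The classes of the $D_i$ satisfy $n$ independent linear relations.}

By step 1 we can write $\one=\sum_Zp_Z\,c(Z)$, with all $p_Z>0$ and $\sum p_Z=1$. Then
\[
\sum_Zp_ZG_Z\equiv H-D\equiv0.
\]
The classes $G_Z$ are effective, so they are all zero. In other words $\sum_ic_i(Z)D_i\equiv H$ for every $Z$.

Fix $Z$, and renumber so that $F(Z)=\{1,\dots,n\}$. By lemma \ref{snc}, the divisor $D$ has simple normal crossings at $Z$. So the adjacent centres are $n$ curves $C_1,\dots,C_n$, where $C_j$ lies on $D_{j'}$ for all $j'\in F(Z)\setminus\{j\}$.

Since $r(Z)=n$, proposition \ref{adj} and lemma \ref{count} show that each $C_j$ meets a divisor $D_i$ with $i>n$. A point $Z_j$ of this intersection is a minimal centre. As $|F(Z_j)|=n$, we have $F(Z_j)=(F(Z)\setminus\{j\})\cup\{i\}$.

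So among the first $n$ coordinates of $c(Z_j)-c(Z)$, the $j$-th is positive and the others vanish. These $n$ vectors are independent, and each gives a relation among the $D_i$.

\smallskip
\emph{Step 3. Conclusion.}

Let $s$ be the dimension of the span of the $D_i$ in $N^1(X)$. We use \cite[Thm.~1.2]{BMSZ18}: if $(X,D)$ is log canonical, $-(K_X+D)$ is nef and $n+s-N<1$, then $X$ is toric and $D$ is contained in a toric boundary.

By step 2 we have $s\le2n$, so this result applies. Both divisors are anticanonical, so $D$ is the toric boundary. Theorem \ref{cas} finishes the proof.
\end{proof}

\begin{proof}[Proof of corollary C]
The exact sequence
\[
\Z^N\to\Pic X\to\Pic(X\setminus\lfloor\Delta\rfloor)\to0
\]
and theorem B give the first inequality. In the second situation we have $\rho(X)\le N\le3n$. If $N=3n$, then $\rho(X)=2n$ by theorem A.
\end{proof}

\noindent{\bf Remark.} The levels are divisible by the Fano index $\iota$ of $X$. So for $\iota\ge2$, proposition \ref{special} gives $\iota\,(N-|F(Z)|)\le N$ for some $Z$. With $k$ as in theorem B, this yields $N\le \iota k/(\iota-1)$. The bound is attained by the toric boundary of a power of $\PP^{\iota-1}$.

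\medskip

\noindent{\bf Towards a bound for all Fano manifolds?}
The method sees only the divisors that have coefficient one in $\Delta$. On a del Pezzo surface of degree one, every anticanonical curve is irreducible while $\rho=9$. There the classes that survive on $X\setminus\lfloor\Delta\rfloor$ are bounded by Noether's formula. A linear bound for their rank in all dimensions, for some choice of $\Delta$, would give a linear bound on $\rho(X)$ by corollary C. When the components of $\lfloor\Delta\rfloor$ span $N^1(X)$, the best constant $C$ with $\rho(X)\le Cn$ lies between $5/2$ and $3$. We do not know its value.

\begin{thebibliography}{BCHM10}

\bibitem[Amb06]{Amb06} F. Ambro, \emph{Basic properties of log canonical centers}, arXiv:math/0611205.

\bibitem[ADHL15]{ADHL15} I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface, \emph{Cox rings}, Cambridge University Press, 2015.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

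\bibitem[BCDD03]{BCDD03} L. Bonavero, C. Casagrande, O. Debarre, S. Druel, \emph{Sur une conjecture de Mukai}, Comment. Math. Helv. 78 (2003).

\bibitem[BH07]{BH07} L. Bonavero, A. H\"oring, \emph{Quasi-lines and their degenerations}, arXiv:math/0702484.

\bibitem[BMSZ18]{BMSZ18} M. Brown, J. McKernan, R. Svaldi, H. Zong, \emph{A geometric characterization of toric varieties}, Duke Math. J. 167 (2018).

\bibitem[Cas06]{Cas06} C. Casagrande, \emph{The number of vertices of a Fano polytope}, Ann. Inst. Fourier 56 (2006).

\bibitem[Cas24]{Cas24} C. Casagrande, \emph{Fano 4-folds with $b_2>12$ are products of surfaces}, Invent. Math. 236 (2024).

\bibitem[Deb03]{Deb03} O. Debarre, \emph{Fano varieties}, in: Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud. 12, Springer, 2003.

\bibitem[GH15]{GH15} G. Gagliardi, J. Hofscheier, \emph{Gorenstein spherical Fano varieties}, Geom. Dedicata 178 (2015).

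\bibitem[GHP25]{GHP25} G. Gagliardi, J. Hofscheier, H. Pearson, \emph{The generalised Mukai conjecture for spherical varieties}, arXiv:2502.21155.

\bibitem[GOST15]{GOST15} Y. Gongyo, S. Okawa, A. Sannai, S. Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. 24 (2015).

\bibitem[HN26]{HN26} Z. He, B. Nill, \emph{Gorenstein toric Fano $d$-varieties have Picard ranks at most $2d$}, arXiv:2611.21074.

\bibitem[HK00]{HK00} Y. Hu, S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[KO15]{KO15} Y. Kawamata, S. Okawa, \emph{Mori dream spaces of Calabi--Yau type and log canonicity of Cox rings}, J. Reine Angew. Math. 701 (2015).

\bibitem[Kol11]{Kol11} J. Koll\'ar, \emph{Sources of log canonical centers}, arXiv:1107.2863; see also \cite[\S4.4]{Kol13}.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

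\bibitem[Nil05]{Nil05} B. Nill, \emph{Gorenstein toric Fano varieties}, Manuscripta Math. 116 (2005).

\bibitem[\O br08]{Obr08} M. \O bro, \emph{Classification of terminal simplicial reflexive $d$-polytopes with $3d-1$ vertices}, Manuscripta Math. 125 (2008).

\bibitem[OAI26]{OAI26} OpenAI, \emph{The generalized Mukai conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[ST10]{ST10} K. Schwede, K. Tucker, \emph{On the number of compatibly Frobenius split subvarieties, prime $F$-ideals, and log canonical centers}, Ann. Inst. Fourier 60 (2010).

\end{thebibliography}
\end{document}
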